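\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{definition}{Definition}

\def\C{\mathbb{C}}
\def\BB{\mathbb{B}}
\def\fA{\mathfrak{A}}
\def\fB{\mathfrak{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Avg}{Avg}

\title[Pinching and strong rigidity]{Negatively $1/12$-pinched K\"ahler manifolds are strongly rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yau conjectured that a compact K\"ahler manifold of negative sectional curvature and dimension at least two is determined, up to conjugation, by its homotopy type. Siu proved this under a stronger curvature hypothesis, which forces harmonic maps of large rank to be holomorphic or anti-holomorphic.

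In this paper, we determine exactly how much pinching of the sectional curvature is needed for Siu's theorem on harmonic maps. We show that a K\"ahler metric whose curvature is negative and pointwise $1/12$-pinched has non-positive complex sectional curvature, and that it is strongly negative wherever the pinching is strict. This proves Yau's conjecture for $1/12$-pinched metrics in every dimension. We then construct complete Stein manifolds with $-12\leq K\leq -1$ which contain a compact ball quotient as a totally geodesic, totally real submanifold. These show that Siu's theorem on harmonic maps fails at the constant $1/12$.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Siu \cite{Siu}, harmonic maps have been the main tool for recovering the complex structure of a K\"ahler manifold from its topology. A compact K\"ahler manifold $M$ is called \textit{strongly rigid} if every compact K\"ahler manifold of the same homotopy type is biholomorphic or conjugate biholomorphic to $M$. Siu's work was motivated by the following conjecture (see \cite{Siu,ChenYang}).

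\begin{conjecture*}[Yau]
A compact K\"ahler manifold of complex dimension $n\geq 2$ with negative sectional curvature is strongly rigid.
\end{conjecture*}

The curvature term in Siu's Bochner formula is a \textit{complex} sectional curvature. For this reason, he assumed that the curvature is \textit{strongly negative}, meaning that
\begin{equation}\label{Siucondition}
R_{i\ov j k\ov \ell}\,\xi^{i\ov j}\,\ov{\xi^{\ell\ov k}}<0
\end{equation}
for every non-zero matrix $\xi$ of rank at most two. Under this assumption, he showed that harmonic maps of sufficiently large rank are holomorphic or anti-holomorphic, and deduced strong rigidity. The non-strict version of \eqref{Siucondition} is equivalent to non-positivity of the complex sectional curvature \cite{LSYY}.

To apply this to Yau's conjecture, one must derive \eqref{Siucondition} from information about real two-planes. For $n=2$, Zheng showed that negative sectional curvature is enough, which settles the conjecture for surfaces (\cite{Zheng}, see also \cite{ZhengBook} Theorem 9.26). In arbitrary dimension, Hern\'andez \cite{Hernandez} and Yau and Zheng \cite{YauZheng} showed that negatively $1/4$-pinched Riemannian metrics have non-positive complex sectional curvature. However, they also showed that a compact K\"ahler manifold with such a metric is a ball quotient, so their criterion gives no further cases of the conjecture. This leaves the following question.

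\begin{question}\label{Mainquestion}
How much pinching of the sectional curvature of a K\"ahler metric is needed for Siu's theorem on harmonic maps to hold?
\end{question}

We say that a metric is \textit{negatively $1/\Lambda$-pinched} if there is a positive function $\kappa$ so that the sectional curvatures at each point $y$ satisfy
\begin{equation}\label{pinching}
-\Lambda\,\kappa(y)\leq K\leq-\kappa(y).
\end{equation}
The pinching is \textit{strict at $y$} if the inequalities at $y$ hold with a constant smaller than $\Lambda$. Positive pinching is defined in the same way. Throughout the paper, manifolds are connected. We find that the answer to Question \ref{Mainquestion} is $1/12$.

\begin{theorem}\label{Maintheorem}
Let $M$ be a negatively $1/12$-pinched K\"ahler manifold of dimension $n\geq2$. Then $M$ has non-positive complex sectional curvature, and its curvature is strongly negative at every point where the pinching is strict. The same statements hold with all signs reversed.
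\end{theorem}

The proof also describes the complex planes on which the curvature can vanish. This allows us to treat harmonic maps in the borderline case.

\begin{theorem}\label{Harmonictheorem}
Let $M$ be a negatively $1/12$-pinched K\"ahler manifold of dimension $n\geq2$ and let $f:N\to M$ be a harmonic map from a compact K\"ahler manifold. Suppose that there is a point $x\in N$ where either
\begin{enumerate}
\item the real rank of $df_x$ is at least three and the pinching is strict at $f(x)$, or
\item the real rank of $df_x$ is greater than $n$.
\end{enumerate}
Then $f$ is holomorphic or anti-holomorphic.
\end{theorem}

\subsection{Applications in complex geometry}

A homotopy equivalence has full rank somewhere, so Theorem \ref{Harmonictheorem} gives the following case of Yau's conjecture.

\begin{corollary}\label{Rigidity}
Every compact, negatively $1/12$-pinched K\"ahler manifold of dimension $n\geq 2$ is strongly rigid.
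\end{corollary}

For $n\geq 3$, we know of no earlier result of this kind with an explicit constant below $1/4$. We do not prove Yau's conjecture without a pinching assumption.

Theorem \ref{Harmonictheorem} also applies to non-compact targets. Let $\BB\subset\C^m$ be the unit ball and let $\Gamma\subset PU(m,1)$ be a torsion-free cocompact lattice. We can determine the best possible pinching of a Stein manifold with fundamental group $\Gamma$.

\begin{corollary}\label{Stein}
Suppose that $m\geq 2$. There exists a Stein manifold with fundamental group $\Gamma$ which carries a complete K\"ahler metric with $-\Lambda\leq K\leq-1$ if and only if $\Lambda\geq 12$.
\end{corollary}

\subsection{Positive curvature and K\"ahler-Ricci flow}

Non-negative complex sectional curvature is preserved by Ricci flow on compact manifolds \cite{BrendleSchoen,NiWolfson}. The positive case of Theorem \ref{Maintheorem} therefore has an immediate consequence.

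\begin{corollary}
If a compact K\"ahler manifold is positively $1/12$-pinched, then its sectional curvature is non-negative along the entire K\"ahler-Ricci flow.
\end{corollary}

\subsection{Examples}

The constant $12$ is attained by an explicit metric on a Grauert tube. Writing $z\cdot w=\sum z_iw_i$, consider the domain
\[
\Omega=\left\{(z,w)\in\BB\times\BB ~:~ |1-z\cdot w|^2<3(1-|z|^2)(1-|w|^2)\right\}
\]
and the potential
\begin{equation}\label{potential}
\Psi(z,w)=-\log\left(\frac{3(1-|z|^2)(1-|w|^2)}{|1-z\cdot w|^2}-1\right).
\end{equation}
Both are invariant under the action $\gamma(z,w)=(\gamma z,\ov{\gamma\ov w})$ of $PU(m,1)$.

\begin{theorem}\label{Tubetheorem}
The quotient $M=\Gamma\backslash\Omega$ is a Stein manifold of dimension $n=2m$, and $\Psi/6$ is the potential of a complete K\"ahler metric on $M$ with
\[ -12\leq K\leq-1. \]
The map $z\mapsto(z,\ov z)$ induces a totally geodesic and totally real embedding of $\Gamma\backslash\BB$ in $M$. This embedding is a harmonic homotopy equivalence of real rank $n$ which is neither holomorphic nor anti-holomorphic.
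\end{theorem}

Taking $m\geq2$, we see that strictness cannot be dropped from the first case of Theorem \ref{Harmonictheorem}, and that the rank condition in the second case cannot be relaxed. Theorem \ref{Maintheorem} is sharp for compact manifolds as well.

\begin{proposition}\label{Compactexample}
Let $n\geq4$ and $\Lambda>12$. Every compact ball quotient of dimension $n$ has a K\"ahler metric with $-\Lambda\leq K\leq-1$ whose complex sectional curvature is positive on some complex two-plane.
\end{proposition}

\section{Background}

In this section, we fix our conventions and state the results on harmonic maps that we will use. Fuller accounts can be found in \cite{Loustau,ZhengBook}.

\subsection{Sectional and anti-bisectional curvature}

Let $V$ be a Hermitian vector space of dimension at least two, whose inner product is linear in the first entry. A \textit{K\"ahler curvature tensor} $S$ on $V$ is a Hermitian form on $\mathrm{Sym}^2V$. We write $S(X,\ov Y,Z,\ov W)$ for its value on the symmetric products $XZ$ and $YW$, and set
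\[
\fB(X,Y)=S(X,\ov X,Y,\ov Y),\quad \fA(X,Y)=S(X,\ov Y,X,\ov Y),\quad H(X)=\fB(X,X).
\]
These are the bisectional curvature, the anti-bisectional curvature (in the terminology of \cite{KhanZhang}), and the holomorphic sectional curvature. Every real polynomial of bidegree $(2,2)$ on $V$ is the function $H$ of exactly one tensor $S$.

We abbreviate $X\otimes\ov Y$ by $X\ov Y$ and regard elements of $V\otimes\ov V$ as matrices, with adjoint $(X\ov Y)^*=Y\ov X$ and Hilbert-Schmidt norm $|\cdot|$. The tensor $S$ defines a symmetric bilinear form on $V\otimes\ov V$, and we let $Q(\xi)=S(\xi,\xi^*)$. Explicitly,
\begin{equation}\label{Qformula}
Q(A\ov B+C\ov D)=\fB(A,B)+\fB(C,D)+2\re S(A,\ov B,D,\ov C).
\end{equation}
For the curvature tensor $R$ of a K\"ahler metric, with $V=T^{1,0}_yM$ and $\ip XY=g(X,\ov Y)$, this is the left hand side of \eqref{Siucondition}.

The real plane spanned by $X+\ov X$ and $Y+\ov Y$ has sectional curvature $k(X,Y)/a(X,Y)$, where
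\begin{equation}\label{ka}
\begin{aligned}
k(X,Y)&=2\fB(X,Y)-2\re\fA(X,Y),\\
a(X,Y)&=4|X|^2|Y|^2-4(\re\ip XY)^2.
\end{aligned}
\end{equation}
We will also use a second description of real planes. If we substitute $X=(A+B)/\sqrt2$ and $Y=\sqrt{-1}(A-B)/\sqrt2$, and let $h=A\ov A-B\ov B$, then
\begin{equation}\label{kah}
k=Q(h)=H(A)+H(B)-2\fB(A,B),\qquad a=2|h|^2-(\Tr h)^2.
\end{equation}

We denote by $S_0$ the tensor with $H(X)=4|X|^4$. Its sectional curvatures lie in $[1,4]$, and its quadratic form is
\begin{equation}\label{model}
Q_0(\xi)=2|\Tr\xi|^2+2|\xi|^2.
\end{equation}
The next lemma is classical (compare \cite{Berger,BishopGoldberg}).

\begin{lemma}\label{Classical}
Suppose that the sectional curvatures of $S$ are at least $\kappa\geq0$. Then
\begin{equation}\label{bisectionalbound}
\fB(X,Y)\geq\kappa\left(2|X|^2|Y|^2-|\ip XY|^2\right).
\end{equation}
If in addition $H(X)\leq\Lambda|X|^4$ for all $X$, then the sectional curvatures are at most $\Lambda$.
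\end{lemma}

\begin{proof}
The first claim follows from $4\fB(X,Y)=k(X,Y)+k(X,\sqrt{-1}Y)$. For the second, we diagonalize the matrix in \eqref{kah} as $h=\lambda_1E\ov E-\lambda_2F\ov F$, where $E,F$ are orthonormal and $\lambda_1,\lambda_2\geq0$. Then $a=(\lambda_1+\lambda_2)^2$ and
\[ k=\lambda_1^2H(E)+\lambda_2^2H(F)-2\lambda_1\lambda_2\fB(E,F)\leq\Lambda a. \qedhere \]
\end{proof}

\subsection{Complex sectional curvature and harmonic maps}

We write a complexified tangent vector of a K\"ahler manifold as $Z=Z'+\ov{Z''}$, with $Z'$ and $Z''$ of type $(1,0)$. The $(1,1)$-part of $Z\wedge W$ is
\begin{equation}\label{xiZW}
\xi(Z,W)=Z'\,\ov{W''}-W'\,\ov{Z''},
\end{equation}
and every matrix of rank at most two has this form. The curvature tensor annihilates the other two parts of $Z\wedge W$. Hence the (unnormalized) complex sectional curvature $R(Z,W,\ov W,\ov Z)$ equals $R(\xi,\xi^*)$ with $\xi=\xi(Z,W)$.

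\begin{theorem*}[Siu \cite{Siu}, Sampson \cite{Sampson}]
Let $f$ be a harmonic map from a compact K\"ahler manifold $N$ to a manifold of non-positive complex sectional curvature. Then $R(Z,W,\ov W,\ov Z)=0$ for all $x\in N$ and all $Z,W\in df(T^{1,0}_xN)$.
\end{theorem*}

\begin{theorem*}[Siu \cite{Siu}]
A harmonic map between K\"ahler manifolds which is holomorphic (respectively, anti-holomorphic) on a non-empty open set is so everywhere.
\end{theorem*}

Finally, we need to know that harmonic maps exist.

\begin{theorem*}[Eells-Sampson \cite{EellsSampson}, Labourie \cite{Labourie}]
Let $f_0$ be a continuous map from a compact Riemannian manifold $N$ to a complete manifold $M$ of negative sectional curvature. Suppose either that $M$ is compact, or that the image of $\pi_1(N)$ fixes no point at infinity of the universal cover of $M$. Then $f_0$ is homotopic to a harmonic map.
\end{theorem*}

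\section{$1/12$-pinching controls the complex sectional curvature}

In this section, we prove Theorem \ref{Maintheorem}. The statement is pointwise, so we work with a K\"ahler curvature tensor $S$ whose sectional curvatures lie in $[1,12]$. For a metric satisfying \eqref{pinching} with $\Lambda=12$, we take $S=-R/\kappa$.

\begin{proposition}\label{Algebraic}
If the sectional curvatures of $S$ lie in $[1,12]$, then $Q(\xi)\geq0$ for every $\xi$ of rank at most two. If $Q(\xi)=0$, then $\xi=A\ov B+C\ov D$ for mutually orthogonal vectors $A,B,C,D$ of equal length.
\end{proposition}

The difficulty is the last term of \eqref{Qformula}. We isolate it by averaging over phases, a device which is familiar from the work of Berger and from Royden's lemma \cite{Royden}. We then remove the resulting error terms by comparing different ways of writing the same matrix $\xi$. The upper curvature bound enters only through the following lemma, which says that totally real planes have curvature at most $5$.

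\begin{lemma}\label{Totallyreal}
If $|A|=|B|$, then
\[ H(A)+H(B)-2\fB(A,B)\leq20\left(|A|^4-|\ip AB|^2\right). \]
\end{lemma}

\begin{proof}
The matrix $h=A\ov A-B\ov B$ is trace-free, so $h=\lambda(E\ov E-F\ov F)$ with $E,F$ orthonormal. Comparing norms gives $\lambda^2=|A|^4-|\ip AB|^2$. By \eqref{bisectionalbound},
\[ Q(h)=\lambda^2\big(H(E)+H(F)-2\fB(E,F)\big)\leq\lambda^2(12+12-4). \qedhere \]
\end{proof}

\subsection{Balanced quadruples}

\begin{definition}[Balanced quadruples]
A quadruple $(A,B,C,D)$ of vectors is balanced if $|A|=|B|$, $|C|=|D|$ and $\ip AC=\ip BD$. It represents the matrix $\xi=A\ov B+C\ov D$.
\end{definition}

For a balanced quadruple, we use the notation
\begin{gather*}
s=|A|^2,\qquad t=|C|^2,\qquad c=\ip AC,\\
p=\ip AB,\qquad q=\ip CD,\qquad \nu=|\ip AD|^2+|\ip CB|^2
\end{gather*}
for the inner products, and
\begin{gather*}
b_1=\fB(A,B),\qquad b_2=\fB(C,D),\\
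T=\fB(A,C)+\fB(B,D),\qquad \Sigma=\re S(A,\ov B,D,\ov C)
\end{gather*}
for the curvatures. Thus $Q(\xi)=b_1+b_2+2\Sigma$, and \eqref{bisectionalbound} gives
\begin{equation}\label{b1b2}
b_1\geq2s^2-|p|^2,\qquad b_2\geq2t^2-|q|^2.
\end{equation}

\subsection{Two averaging estimates}

We now prove two lower bounds in which $T$ appears with opposite signs.

\begin{lemma}\label{Firstaverage}
Every balanced quadruple satisfies
\begin{equation}\label{first}
b_1+b_2+4\Sigma+T\geq2(s+t)^2-|p-q|^2.
\end{equation}
\end{lemma}

\begin{proof}
For complex numbers $\beta,\gamma$ of modulus one, let
\[ X=A-\beta\gamma D,\qquad Y=\beta B+\gamma C. \]
We average the inequality $k(X,Y)\geq a(X,Y)$ over $\beta$ and $\gamma$. In the symmetric product
\[ XY=\beta AB+\gamma AC-\beta^2\gamma DB-\beta\gamma^2DC, \]
the four coefficients are distinct characters, up to sign. Therefore
\[ \Avg\fB(X,Y)=b_1+b_2+T. \]
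The only character which occurs in both $X^2$ and $Y^2$ is $\beta\gamma$, in the terms $-2\beta\gamma AD$ and $2\beta\gamma BC$. Therefore $\Avg\re\fA(X,Y)=-4\Sigma$, and the left hand side of \eqref{first} is $\frac12\Avg k(X,Y)$.

On the other hand, $\Avg|X|^2|Y|^2=(s+t)^2$ and
\[ \re\ip XY=\re\Big(\ov\beta\,(p-q)+\ov\gamma\,\big(\ip AC-\ip BD\big)\Big)=\re\big(\ov\beta\,(p-q)\big). \]
The mean square of this quantity is $\frac12|p-q|^2$, so the right hand side of \eqref{first} is $\frac12\Avg a(X,Y)$.
\end{proof}

\begin{lemma}\label{Secondaverage}
Every balanced quadruple satisfies
\begin{equation}\label{second}
2b_1+2b_2+4\Sigma-T\geq-3(s+t)^2+5|p+q|^2+4\nu-10|c|^2.
\end{equation}
\end{lemma}

\begin{proof}
For $|\zeta|=1$, let
\[ A_\zeta=\frac{A+\zeta C}{\sqrt2},\qquad B_\zeta=\frac{B+\zeta D}{\sqrt2}. \]
The quadruple $(A_\zeta,B_\zeta,A_{-\zeta},B_{-\zeta})$ is balanced and represents the same matrix $\xi$. We have
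\begin{equation}\label{zetaproducts}
\begin{aligned}
|A_\zeta|^2&=\tfrac12(s+t)+\re(\ov\zeta c),\\
p_\zeta:=\ip{A_\zeta}{B_\zeta}&=\tfrac12\left(p+q+\ov\zeta\ip AD+\zeta\ip CB\right).
\end{aligned}
\end{equation}
The left hand side of \eqref{first} can be written as $2Q(\xi)-b_1-b_2+T$. Applied to the new quadruple, Lemma \ref{Firstaverage} thus reads
\begin{multline}\label{zetainequality}
2Q(\xi)-\fB(A_\zeta,B_\zeta)-\fB(A_{-\zeta},B_{-\zeta})+\fB(A_\zeta,A_{-\zeta})+\fB(B_\zeta,B_{-\zeta})\\
\geq2(s+t)^2-|p_\zeta-p_{-\zeta}|^2.
\end{multline}
Since $2A_\zeta A_{-\zeta}=A^2-\zeta^2C^2$ and $2A_\zeta^2=A^2+2\zeta AC+\zeta^2C^2$, averaging in $\zeta$ gives
\[ \Avg\fB(A_\zeta,A_{-\zeta})=\tfrac14\big(H(A)+H(C)\big)=\Avg H(A_\zeta)-\fB(A,C). \]
The same identity holds for $B$ and $D$. Hence the average of \eqref{zetainequality} is
\[ 2Q(\xi)-T+\Avg\big(H(A_\zeta)+H(B_\zeta)-2\fB(A_\zeta,B_\zeta)\big)\geq2(s+t)^2-\nu. \]
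By Lemma \ref{Totallyreal} and \eqref{zetaproducts}, the remaining average is at most
\[ 20\Avg\left(|A_\zeta|^4-|p_\zeta|^2\right)=5(s+t)^2+10|c|^2-5|p+q|^2-5\nu. \]
This proves \eqref{second}.
\end{proof}

If $A,B,C,D$ are orthonormal, the sum of \eqref{b1b2}, \eqref{first} and \eqref{second} is $4Q(\xi)\geq4+8-12=0$. It remains to show that no other configuration is worse.

\subsection{Combining the estimates}

\begin{lemma}\label{Combined}
Every balanced quadruple satisfies
\begin{equation}\label{combined}
4Q(\xi)\geq3(s-t)^2+2|p+q|^2+4\nu-10|c|^2-\tfrac32|p-q|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $r\in[\frac23,\frac32]$. If we multiply $A,B$ by $r^{1/4}$ and $C,D$ by $r^{-1/4}$, the quadruple stays balanced and $\Sigma,T,\nu,c$ do not change. For the rescaled quadruple, \eqref{second} becomes
\begin{multline*}
2rb_1+2r^{-1}b_2+4\Sigma-T\geq-3\left(rs^2+2st+r^{-1}t^2\right)\\
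+5\left(r|p|^2+2\re(p\ov q)+r^{-1}|q|^2\right)+4\nu-10|c|^2.
\end{multline*}
To this we add \eqref{first}, as well as the two inequalities \eqref{b1b2} with the non-negative weights $3-2r$ and $3-2r^{-1}$. The left hand sides sum to $4Q(\xi)$, and we obtain
\begin{multline*}
4Q(\xi)\geq(8-7r)s^2+(8-7r^{-1})t^2-2st\\
+(7r-4)|p|^2+(7r^{-1}-4)|q|^2+12\re(p\ov q)+4\nu-10|c|^2.
\end{multline*}
By Cauchy-Schwarz, we may set $x=\sqrt{s^2-|p|^2}$ and $y=\sqrt{t^2-|q|^2}$. In terms of $G(r)=(1-r)x^2+(1-r^{-1})y^2$, the previous inequality is
\begin{equation}\label{withG}
4Q(\xi)\geq7G(r)+(s-t)^2+\tfrac92|p+q|^2-\tfrac32|p-q|^2+4\nu-10|c|^2.
\end{equation}

We claim that $G(r)\geq\frac13(x-y)^2$ for some $r\in[\frac23,\frac32]$. When $x=y$, we take $r=1$. Otherwise, we may assume by symmetry that $x>y$, and there are two cases.
\begin{enumerate}
\item If $y\geq\frac23x$, then $G(y/x)=(x-y)^2$.
\item If $y<\frac23x$, then $G(\frac23)=\frac13(x^2-\frac32y^2)\geq\frac13(x^2-xy)\geq\frac13(x-y)^2$.
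\end{enumerate}
The planar vectors $(x,|p|)$ and $(y,|q|)$ have lengths $s$ and $t$, so the triangle inequality gives
\[ (s-t)^2\leq(x-y)^2+(|p|-|q|)^2\leq(x-y)^2+|p+q|^2. \]
For our choice of $r$, it follows that $7G(r)\geq2(x-y)^2\geq2(s-t)^2-2|p+q|^2$. Substituting this in \eqref{withG} proves the lemma.
\end{proof}

\subsection{Choosing the quadruple}

There are two negative terms in \eqref{combined}. Either one can be made to vanish by a suitable choice of quadruple, and we use both choices.

\begin{proof}[Proof of Proposition \ref{Algebraic}]
By the singular value decomposition, $\xi$ is represented by a balanced quadruple with $c=0$. If we multiply both rows $(A,C)$ and $(B,D)$ on the right by the same matrix in $U(2)$, we get another balanced quadruple which represents $\xi$. This operation conjugates the two matrices
\[
\begin{pmatrix}s&c\\ \ov c&t\end{pmatrix}\qquad\text{and}\qquad
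\begin{pmatrix}p&\ip AD\\ \ip CB&q\end{pmatrix}
\]
by a unitary matrix. It therefore preserves $p+q$, as well as
\[ \delta=(s-t)^2+4|c|^2\qquad\text{and}\qquad\varepsilon=|p-q|^2+2\nu, \]
which are twice the squared norms of their trace-free parts.

For the quadruple with $c=0$, Lemma \ref{Combined} implies that
\begin{equation}\label{choiceone}
4Q(\xi)\geq3\delta-\tfrac32\varepsilon+2|p+q|^2.
\end{equation}
By the Toeplitz-Hausdorff theorem, the numerical range of the second matrix is convex, so it contains $(p+q)/2$. Hence that matrix is unitarily conjugate to one with equal diagonal entries. For the corresponding quadruple we have $p=q$, and Lemma \ref{Combined} implies that
\begin{equation}\label{choicetwo}
4Q(\xi)\geq-\tfrac52\delta+2\varepsilon+2|p+q|^2.
\end{equation}
Adding \eqref{choiceone} and \eqref{choicetwo}, we find that
\[ 16\,Q(\xi)\geq\delta+\varepsilon+8|p+q|^2\geq0. \]
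If $Q(\xi)=0$, then $s=t$ and $c=p=q=\nu=0$. In other words, the four vectors are orthogonal and have the same length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Maintheorem}]
The sign of the complex sectional curvature follows by applying Proposition \ref{Algebraic} to $S=-R/\kappa$, or to $S=R/\kappa$ in the positive case. Where the pinching is strict, we can choose $\kappa$ so that the sectional curvatures of $S$ lie in $[1,\Lambda]$ with $\Lambda<12$. Pick $\eta>0$ with $\Lambda\leq12(1-4\eta)$. Then Proposition \ref{Algebraic} applies to $(S-\eta S_0)/(1-4\eta)$. By \eqref{model}, we get $Q(\xi)\geq2\eta|\xi|^2$ for every $\xi$ of rank at most two.
\end{proof}

\section{Geometric Consequences}

We now prove Theorem \ref{Harmonictheorem} and its corollaries. Apart from the treatment of the borderline case, the arguments follow Siu \cite{Siu}.

\subsection{Harmonic maps}

\begin{proof}[Proof of Theorem \ref{Harmonictheorem}]
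Let $L=df(T^{1,0}_xN)$, and let $L'$ and $L''$ be its images under the maps $Z\mapsto Z'$ and $Z\mapsto Z''$. These are complex subspaces of $T^{1,0}_{f(x)}M$. We have $\partial f=0$ at $x$ exactly when $L'=0$, and $\ov\partial f=0$ at $x$ exactly when $L''=0$. Moreover,
\begin{equation}\label{rank}
\operatorname{rank}_{\mathbb R}df_x=\dim_\C(L+\ov L)\leq2\dim_\C L.
\end{equation}
In particular, $\dim L\geq2$ under either hypothesis. By Theorem \ref{Maintheorem} and the Siu-Sampson theorem, $Q(\xi(Z,W))=0$ for all $Z,W\in L$.

Suppose that $L'$ and $L''$ are both non-zero. Then the vectors $Z\in L$ with $Z'\neq0$ and $Z''\neq0$ are dense in $L$. For such a vector, \eqref{xiZW} shows that $\xi(Z,W)=0$ only if $W\in\C Z$. Thus $Q$ vanishes on the non-zero matrix $\xi(Z,W)$ for every $W\in L\setminus\C Z$. Under the first hypothesis, this contradicts strong negativity at $f(x)$.

Under the second hypothesis, we use the equality case of Proposition \ref{Algebraic}. It shows that $\xi(Z,W)$ has rank two, and that its image is orthogonal to the image of its adjoint. Consequently,
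\[ \operatorname{span}(Z',W')\qquad\text{and}\qquad\operatorname{span}(Z'',W'') \]
are two-dimensional and orthogonal. The first property shows that $W'$ and $W''$ are non-zero for every non-zero $W\in L$, so $\dim L'=\dim L''=\dim L$. The second shows, by density, that $L'\perp L''$. Hence $2\dim L\leq n$, which contradicts \eqref{rank}.

We conclude that $\partial f$ or $\ov\partial f$ vanishes at $x$. Both hypotheses are open conditions, so the same is true at all nearby points. Since $df_x\neq0$, one of $\partial f$ and $\ov\partial f$ is non-zero on a neighborhood of $x$, and so the other vanishes near $x$. Siu's unique continuation theorem finishes the proof.
\end{proof}

\subsection{Strong rigidity}

\begin{proof}[Proof of Corollary \ref{Rigidity}]
Let $M$ be the pinched manifold and let $N$ be a compact K\"ahler manifold of the same homotopy type. By the Eells-Sampson theorem, there is a harmonic homotopy equivalence $f:N\to M$. Its degree is $\pm1$, so it has real rank $2n>n$ somewhere. By Theorem \ref{Harmonictheorem}, $f$ is holomorphic after possibly conjugating the complex structure of $N$.

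A compact analytic subset of positive dimension in a K\"ahler manifold is non-zero in homology, so it cannot lie in a fiber of $f$. Thus $f$ is a finite holomorphic map of degree one onto a manifold, and hence a biholomorphism.
\end{proof}

\subsection{Optimal pinching for Stein manifolds}

\begin{proof}[Proof of Corollary \ref{Stein}]
For $\Lambda\geq12$, an example is given by Theorem \ref{Tubetheorem}, which we prove in the next section. Conversely, suppose that $M$ is a complete K\"ahler manifold with $\pi_1(M)\cong\Gamma$ and $-\Lambda\leq K\leq-1$, where $\Lambda<12$. Both $M$ and $N=\Gamma\backslash\BB$ are aspherical, so they are homotopy equivalent.

In pinched negative curvature, a discrete group which fixes a point at infinity is virtually nilpotent \cite{Bowditch}. Since $\Gamma$ has exponential growth, it fixes no such point, and Labourie's theorem provides a harmonic homotopy equivalence $f:N\to M$. Its composition with a smooth homotopy inverse has degree one, so $f$ has real rank $2m\geq4$ somewhere. By Theorem \ref{Harmonictheorem}, $f$ is holomorphic or anti-holomorphic. As $N$ is compact and $f$ is not constant, $M$ cannot be Stein.
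\end{proof}

\section{Examples}\label{examples}

In this section, we prove Theorem \ref{Tubetheorem} and Proposition \ref{Compactexample}. Both rely on the same estimate.

\subsection{A curvature tensor built from a bilinear form}

We write vectors in $\C^m\oplus\C^m\oplus\C^l$ as $X=(X_1,X_2,X_3)$, and we denote the corresponding blocks of a Hermitian matrix $h$ by $h_{ij}$.

\begin{lemma}\label{Bilinear}
Let $b(u,v)=u\cdot\Theta v$, where $\Theta$ is a matrix of operator norm at most one. Let $Q_b$ be the quadratic form of the tensor with $H(X)=|b(X_1,X_2)|^2$. Then for every $h=A\ov A-B\ov B$,
\[ Q_b(h)\geq-\tfrac12\left(|h_{11}|^2+|h_{22}|^2\right). \]
\end{lemma}

\begin{proof}
Replacing $A_2$ and $B_2$ by $\Theta A_2$ and $\Theta B_2$ does not increase $|h_{22}|$, so we may assume that $\Theta$ is the identity. Let
\[ \alpha=A_1\cdot A_2,\qquad\beta=A_1\cdot B_2,\qquad\gamma=B_1\cdot A_2,\qquad\delta=B_1\cdot B_2. \]
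For this tensor $\fB(A,B)=\frac14|\beta+\gamma|^2$, so \eqref{kah} gives
\begin{align*}
2Q_b(h)&=2|\alpha|^2+2|\delta|^2-|\beta+\gamma|^2\\
&\geq\left(|\alpha|^2+|\delta|^2-|\beta|^2-|\gamma|^2\right)+2\left(|\alpha\delta|-|\beta\gamma|\right).
\end{align*}
The first term on the right is $\Tr(h_{11}h_{22}^T)$, which is at least $-|h_{11}||h_{22}|$. By the Cauchy-Binet formula, the second term is at least
\[ -2|\alpha\delta-\beta\gamma|\geq-2|A_1\wedge B_1|\,|A_2\wedge B_2|. \]
This is also at least $-|h_{11}||h_{22}|$, because
\[ |h_{ii}|^2=|A_i|^4+|B_i|^4-2|\ip{A_i}{B_i}|^2\geq2|A_i\wedge B_i|^2. \]
Hence $Q_b(h)\geq-|h_{11}||h_{22}|$, which implies the lemma.
\end{proof}

\subsection{A tube around a ball quotient}

\begin{proof}[Proof of Theorem \ref{Tubetheorem}]
Let
\[ \rho(z,w)=\log\frac{|1-z\cdot w|^2}{(1-|z|^2)(1-|w|^2)}. \]
This function is a potential for a product metric on $\BB\times\BB$. It also equals $2\log\cosh d(z,\ov w)$, where $d$ is the distance on $\BB$ with holomorphic sectional curvature $-4$. We have $\Omega=\{\rho<\log3\}$ and $\Psi=-\log(3e^{-\rho}-1)$. In terms of $\mu=(1-e^\rho/3)^{-1}\geq\frac32$,
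\[ \Psi_i=\mu\rho_i,\qquad g_{i\ov j}:=\Psi_{i\ov j}=\mu\rho_{i\ov j}+\mu(\mu-1)\rho_i\rho_{\ov j}. \]
Thus $g$ is a K\"ahler metric and $|\partial\Psi|_g^2\leq\mu/(\mu-1)\leq3$. Since $\Gamma$ is cocompact, $\Psi$ descends to a strictly plurisubharmonic exhaustion of $M$ with bounded gradient. It follows that $M$ is Stein \cite{Grauert} and that $g$ is complete.

The projection $(z,w)\mapsto z$ makes $M$ a bundle of geodesic balls over $\Gamma\backslash\BB$, and $z\mapsto(z,\ov z)$ gives the section formed by their centers. This section is a homotopy equivalence. In $\Omega$, it is the fixed set of the anti-holomorphic isometry $(z,w)\mapsto(\ov w,\ov z)$, so it is totally geodesic and totally real. Its induced metric is $PU(m,1)$-invariant, and hence a multiple of the complex hyperbolic metric. The embedding is therefore harmonic. It is neither holomorphic nor anti-holomorphic since $M$ is Stein.

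It remains to show that the sectional curvatures of $S=-R_g$ lie in $[\frac16,2]$. By invariance, it suffices to do so at the points $(0,\tau e_1)$ with $\tau\geq0$ and $\tau^2<\frac23$. At such a point, we have
\[ \mu=\frac{3-3\tau^2}{2-3\tau^2},\qquad\text{and we set}\qquad b(u,v)=u_1v_1+\sqrt{1-\tau^2}\sum_{j\geq2}u_jv_j. \]
In Appendix \ref{Verification}, we identify the tangent space isometrically with a hyperplane in $\C^m\oplus\C^m\oplus\C$, and show that $S$ is the restriction of the tensor with
\begin{equation}\label{tubecurvature}
H(X)=2|X|^4-\frac4\mu|X_1|^2|X_2|^2+\frac{4}{\mu(2-\tau^2)}|b(X_1,X_2)|^2.
\end{equation}

Let $h=A\ov A-B\ov B$. The quadratic forms associated with $|X|^4$ and $|X_1|^2|X_2|^2$ take the values
\[ \tfrac12\left((\Tr h)^2+|h|^2\right)\qquad\text{and}\qquad\tfrac12\left(\Tr h_{11}\Tr h_{22}+|h_{12}|^2\right) \]
on $h$. Observe that
\[ \Tr h_{11}\Tr h_{22}\leq\tfrac14(\Tr h-h_{33})^2\leq\tfrac12\left((\Tr h)^2+h_{33}^2\right). \]
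For the coefficients in \eqref{tubecurvature}, we have
\[ \mu\geq\frac32\qquad\text{and}\qquad\mu(2-\tau^2)=3\,\frac{2-3\tau^2+\tau^4}{2-3\tau^2}\geq3. \]
Combining these facts with Lemma \ref{Bilinear}, we obtain
\begin{align*}
Q(h)&\geq(\Tr h)^2+|h|^2-\tfrac23\left((\Tr h)^2+h_{33}^2+2|h_{12}|^2+|h_{11}|^2+|h_{22}|^2\right)\\
&\geq\tfrac13\left((\Tr h)^2+|h|^2\right).
\end{align*}
Since $a\leq2|h|^2$ in \eqref{kah}, the sectional curvatures of $S$ are at least $\frac16$.

Finally, $|b(X_1,X_2)|\leq|X_1||X_2|$ and $2-\tau^2\geq1$, so $H(X)\leq2|X|^4$. By Lemma \ref{Classical}, the sectional curvatures of $S$ are at most $2$. The metric $g/6$ therefore satisfies $-12\leq K\leq-1$.
\end{proof}

\subsection{Compact examples}

\begin{proof}[Proof of Proposition \ref{Compactexample}]
On $\C^n=\C^2\oplus\C^2\oplus\C^{n-4}$, let $P$ be the tensor with
\[ H_P(X)=8\left(|X_1|^4+|X_2|^4+|X_1\cdot X_2|^2\right). \]
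The quadratic form associated with $|X_i|^4$ is at least $\frac12|h_{ii}|^2$, so $P$ has non-negative sectional curvature by Lemma \ref{Bilinear}. Since $H_P(X)\leq8|X|^4$, its sectional curvatures lie in $[0,8]$.

Let $e_1,e_2$ and $f_1,f_2$ be the standard bases of the two copies of $\C^2$, and let $\xi=e_1\ov{f_2}-e_2\ov{f_1}$. From \eqref{Qformula} and \eqref{model}, we find that $Q_P(\xi)=-4$ and $Q_0(\xi)=4$. Choose $\lambda>1$ with $4+8\lambda<\Lambda$. For $0\leq\sigma\leq1$, the sectional curvatures of $S_0+\sigma\lambda P$ lie in $[1,4+8\lambda]$. For $\sigma=1$, its quadratic form is negative on $\xi$.

Now normalize the metric of the ball quotient so that $-R=S_0$, and take holomorphic normal coordinates $z$ at a point. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and equal to $0$ on $[-1,\infty)$. For large $j$, we add
\[ \varphi_j(z)=\frac\lambda4\,\chi\!\left(\frac{\log|z|}{j}\right)H_P(z) \]
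to the K\"ahler potential. This function is smooth and supported in $|z|\leq e^{-j}$. Its derivatives of order at most three are $O(e^{-j})$. In its fourth derivatives, every term which involves a derivative of $\chi$ is $O(1/j)$. Thus, on the support of $\varphi_j$, the new metric satisfies
\[ -R=S_0+\chi\lambda P+O(1/j), \]
and $\chi=1$ at the origin. For $j$ large, a constant multiple of this metric has the required properties.
\end{proof}

\subsection{Dimension three}

These examples require $n\geq4$, while for $n=2$ no pinching is needed. When $n=3$, there is no room for four orthogonal vectors, so Proposition \ref{Algebraic} and a compactness argument show that the constant $12$ can be increased. We do not know by how much.

\begin{question}
What is the optimal constant in Theorem \ref{Maintheorem} for K\"ahler threefolds?
\end{question}

\appendix
\section{Verification of the curvature of the tube}\label{Verification}

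Here we derive \eqref{tubecurvature}. Near $(0,\tau e_1)$, we use the holomorphic coordinates $(u,v)$ given by
\[ z=u,\qquad w=\frac{\left(v_1+\tau,\sqrt{1-\tau^2}\,v_2,\dots,\sqrt{1-\tau^2}\,v_m\right)}{1+\tau v_1}. \]
Setting $y=\tau(v_1-u_1)-b(u,v)$, we have
\[ 1-|w|^2=\frac{(1-\tau^2)(1-|v|^2)}{|1+\tau v_1|^2},\qquad1-z\cdot w=\frac{1+y}{1+\tau v_1}. \]
In what follows, $\mu$ denotes the constant $(3-3\tau^2)/(2-3\tau^2)$, so that $\mu-1=1/(2-3\tau^2)$. Up to a pluriharmonic function, \eqref{potential} equals $-\log F$, where
\begin{align*}
F&=\mu(1-|u|^2)(1-|v|^2)-(\mu-1)|1+y|^2\\
&=|1-(\mu-1)y|^2-\mu|u|^2-\mu|v|^2-\mu(\mu-1)|y|^2+\mu|u|^2|v|^2.
\end{align*}
Consider the holomorphic map
\[ \Phi(u,v)=\frac{\sqrt\mu}{1-(\mu-1)y}\left(u,\;v,\;\sqrt{\mu-1}\,y\right) \]
to $\C^m\oplus\C^m\oplus\C$. Dividing $F$ by $|1-(\mu-1)y|^2$ and expanding the logarithm, we see that $g$ has a potential of the form
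\[ \psi=|\Phi|^2+\tfrac12|\Phi|^4-\mu|u|^2|v|^2+O\left(|(u,v)|^5\right). \]
In particular, $d\Phi_0$ is an isometry from the tangent space onto the hyperplane
\begin{equation}\label{hyperplane}
X_3=\tau\sqrt{\mu-1}\;(X_2-X_1)\cdot e_1.
\end{equation}

We now apply the formula
\[ -R_{i\ov jk\ov\ell}=\psi_{i\ov jk\ov\ell}-g^{p\ov q}\psi_{ik\ov q}\,\psi_{p\ov j\,\ov\ell} \]
to a tangent vector $(u,v)$ at the origin, whose image under $d\Phi_0$ we call $X$. The term $|\Phi|^2$ contributes the squared norm of the part of $\Phi''$ normal to \eqref{hyperplane}, where $\Phi''$ is the second derivative of $\Phi$ in the direction $(u,v)$. The other two terms contribute $2|X|^4-4\mu|u|^2|v|^2$.

Differentiating the denominator of $\Phi$ only produces a multiple of $X$. Thus, modulo the hyperplane, $\Phi''$ equals $\big(0,0,-2\sqrt{\mu(\mu-1)}\,b(u,v)\big)$. By \eqref{hyperplane}, its normal part has squared norm
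\[ \frac{4\mu(\mu-1)|b(u,v)|^2}{1+2\tau^2(\mu-1)}=\frac{4\mu|b(u,v)|^2}{2-\tau^2}. \]
Substituting $X_1=\sqrt\mu\,u$ and $X_2=\sqrt\mu\,v$ gives \eqref{tubecurvature}.

\end{document}
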